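\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\gm}{\gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
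\newcommand{\na}{\nabla}
\newcommand{\ov}{\overline}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\RE}{Re}

\title[Maxwell's equations with $W^{1,2}$ coefficients]{Uniqueness in the inverse problem for Maxwell's equations with $W^{1,2}$ coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Om\subset\R^3$ be a bounded Lipschitz domain filled with an isotropic medium, and fix a frequency $\om>0$. Suppose that the permittivity, the permeability and the conductivity belong to $W^{1,2}(\Om)\cap L^\infty(\Om)$, and that the first two have a positive lower bound. Then all three are determined by the tangential boundary values of the time-harmonic electromagnetic fields. No continuity or smallness is required. Data on an arbitrary open part of the boundary suffice if the medium is known, and of class $W^{1,3}$, in a connected layer along the boundary.
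\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{defn}
Let $\Om\subset\R^3$ be a bounded Lipschitz domain with outer normal $\nu$, and let $\om>0$. A pair $\gm\in L^\infty(\Om,\C)$, $\mu\in L^\infty(\Om,\R)$ is \emph{admissible} if $\RE\gm\ge c$ and $\mu\ge c$ for some $c>0$. For a relatively open set $\Sigma\subset\pa\Om$, the \emph{Cauchy data set} $\Cc_\Sigma(\gm,\mu)$ consists of the pairs $(\nu\times E,(\nu\times H)|_\Sigma)$, where $E,H\in H(\curl,\Om)$ satisfy $\supp(\nu\times E)\subset\Sigma$ and
\begin{equation}\label{maxwell}
\curl E=i\om\mu H,\qquad \curl H=-i\om\gm E\qquad\text{in }\Om.
\end{equation}
\end{defn}

Here $\mu$ is the permeability, $\RE\gm$ is the permittivity and $\om\operatorname{Im}\gm$ is the conductivity. Our aim is to show that the Cauchy data determine the medium as soon as its coefficients have one derivative in $L^2$.

\begin{thm}\label{Thm::main}
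Let $\Om\subset\R^3$ be a bounded Lipschitz domain and let $\om>0$. Let $(\gm_1,\mu_1)$ and $(\gm_2,\mu_2)$ be admissible pairs with $\gm_j,\mu_j\in W^{1,2}(\Om)$. Then $\gm_1=\gm_2$ and $\mu_1=\mu_2$ under either of the following hypotheses.
\begin{enumerate}[(i)]
\item $\Cc_{\pa\Om}(\gm_1,\mu_1)=\Cc_{\pa\Om}(\gm_2,\mu_2)$.
\item $\Cc_{\Sigma}(\gm_1,\mu_1)=\Cc_{\Sigma}(\gm_2,\mu_2)$ for some non-empty open $\Sigma\subset\pa\Om$, and there is a compact set $K\subset\Om$, with $\Om\setminus K$ connected, such that the two pairs coincide on $\Om\setminus K$ and belong to $W^{1,3}(\Om\setminus K)$.
\end{enumerate}
\end{thm}

The frequency may be resonant, and in (i) the boundary values of the coefficients are not assumed to be known. The coefficients may be discontinuous. For instance, $2+\sin(|x|^{-s})$ is allowed for $0<s<\frac12$.

The problem was formulated by Somersalo, Isaacson and Cheney \cite{SIC92}. For smooth media it was solved by Ola, P\"aiv\"arinta and Somersalo \cite{OPS93}, and the proof was simplified in \cite{OS96}. Caro and Zhou \cite{CZ14} proved uniqueness for $C^1$ coefficients and Pichler \cite{Pi18} for Lipschitz coefficients. To our knowledge the problem has remained open for coefficients with unbounded gradient, even in the scale-invariant class $W^{1,3}$. Part (i) settles this case and goes below the scale-invariant exponent. Part (ii) was known for $C^{1,1}$ coefficients, by work of Brown, Marletta and Reyes \cite{BMR16}.

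More is known for Calder\'on's problem for the scalar equation $\dv(\gm\na u)=0$. Uniqueness was proved for $C^1$ conductivities by Haberman and Tataru \cite{HT13}, and for Lipschitz ones by Caro and Rogers \cite{CR16}. The class $W^{1,n}$ was treated by Haberman \cite{Ha15} in dimensions $n=3,4$, and recently by Chen, Jiang, Liu and Tao \cite{CJLT26} in higher dimensions. Further recent work on the regularity threshold can be found in \cite{Hol26,Bor26}, and a counterexample with bounded measurable conductivities is given in the preprint \cite{Op26}. We make no claim about the scalar problem.

The idea behind our proof has a parallel in unique continuation, namely in Wolff's method \cite{Wo90} as applied by Shi \cite{Sh24} to the inequality $|\ov\pa u|\le V|u|$. There the Carleman inequality has a constant that grows with the weight parameter, so the potential cannot be absorbed. One lets the parameter range over a dyadic interval and shows that absorption can fail only on disjoint sets, each of which uses up a definite part of the norm of $V$. Adding these parts gives a contradiction. We meet the same obstacle when we construct exponentially growing solutions of \eqref{maxwell}, and we answer it by the same kind of count, with orthogonal vectors in place of disjoint sets. For the weight $e^{\tau x_1}$, $\tau\in[T,2T]$, the potential is represented by a finite matrix $\mathsf M$, and
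\begin{equation}\label{count}
\ve^2\cdot\#\{\text{singular values of $\mathsf M$ larger than $\ve$}\}\le\|\mathsf M\|_{\HS}^2 .
\end{equation}
We use this to show that, on average over $\tau$ and over rotations, absorption fails in only $o(T)$ directions. On the other hand there are $T$ almost orthogonal incident waves at our disposal. We can therefore discard the bad directions, and the remaining waves suffice to identify the coefficients. This proves (i), where Wolff's lemma on measures is not itself needed. For (ii) we also use that lemma, as in \cite{Sh24}, to carry information through the $W^{1,3}$ layer.

The averaging goes back to \cite{HT13,NS14,Ha15}. Averages of trace norms were used for the scalar problem in \cite{CJLT26}, which is the closest precedent that we know for this part of the argument. The periodic setting is due to H\"ahner \cite{Hn96}, and the passage from local to full data follows Ammari and Uhlmann \cite{AU04}.

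Three further points are specific to Maxwell's equations. First, the reduction to a matrix Schr\"odinger equation, for which we use a symmetric $4\times4$ variant of the system in \cite{OS96}, produces a potential that need not be bounded from $W^{1,2}$ to $W^{-1,2}$. We work in an energy space adapted to the coefficients and control the high frequencies by a div--curl estimate. Second, a solution of the reduced system gives an electromagnetic field only if it satisfies a gauge condition. We show that this costs another $o(T)$ dimensions. Third, the argument of \cite{CZ14} recovers the two functions
\[
\gm^{-1/2}\Delta\gm^{1/2}-\om^2\gm\mu,\qquad \mu^{-1/2}\Delta\mu^{1/2}-\om^2\gm\mu,
\]
and ends with unique continuation for a coupled system. For $W^{1,2}$ coefficients that system has an $L^2$ drift, well outside the range of Wolff's theorem \cite{Wo92}. We avoid it by pairing waves of different polarizations, which gives the product $\gm\mu$ directly.

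Our count is exactly balanced at the exponent $2$, and we leave two questions open.

\begin{ques}
Does Theorem \ref{Thm::main} (i) fail for admissible pairs in $W^{1,p}(\Om)$ when $p<2$?
\end{ques}

\begin{ques}
Can $W^{1,3}$ be replaced by $W^{1,2}$ in Theorem \ref{Thm::main} (ii)?
\end{ques}

We close with some notation. The dot product and all pairings are bilinear, $X'$ is the space of continuous linear functionals on $X$, and $\mathsf M^t$ is the transpose of $\mathsf M$. We put $B=B(0,1)$ and $\widehat f(\eta)=\langle f,e^{ix\cdot\eta}\rangle$. For functions $\|\cdot\|$ is the $L^2$ norm. For operators $\|\cdot\|$, $\|\cdot\|_\HS$ and $\|\cdot\|_\tr$ are the operator, Hilbert--Schmidt and trace norms, and $\#_\ve(\mathsf M)$ is the number of singular values larger than $\ve$. In Sections 3--5, the constants implicit in $\lesssim$ and $\approx$ depend only on $\om$ and on the upper and lower bounds for the coefficients.

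\section{The orthogonality relation and boundary values}

In this section we allow $\mu$ to be complex, with $\RE\mu\ge c$. Let $H_0(\curl)$ be the closure of $C_c^\infty(\Om)$ in $H(\curl)=H(\curl,\Om)$; it is the kernel of the tangential trace. Set
\[
\Bc(E,E')=\int_\Om\gm E\cdot E'-\om^{-2}\mu^{-1}\curl E\cdot\curl E',
\]
and define $\mathcal L:H(\curl)\to H_0(\curl)'$ by $\mathcal LE=\Bc(E,\cdot)$. Then $\mathcal LE=0$ if and only if $E$ and $H=(i\om\mu)^{-1}\curl E$ satisfy \eqref{maxwell}. In that case we call $E$ a \emph{solution} for $(\gm,\mu)$. A subscript $j=1,2$ on $\Bc$, $\mathcal L$ and similar objects refers to the pair $(\gm_j,\mu_j)$.

\begin{lemma}\label{Lem::orth}
Let $E_j$ be a solution for $(\gm_j,\mu_j)$, $j=1,2$. If the Cauchy data sets on $\pa\Om$ agree, then
\begin{equation}\label{orth}
\Bc_1(E_1,E_2)=\Bc_2(E_1,E_2).
\end{equation}
If the Cauchy data sets on $\Sigma$ agree and $B_0$ is a ball with $\ov{B_0}\cap\pa\Om\subset\Sigma$, then \eqref{orth} holds provided that $E_1$ and $E_2$ lie in $\Yc:=H_0(\curl)+C_c^\infty(B_0)|_\Om$.
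\end{lemma}

\begin{proof}
Let $(\tilde E,\tilde H)$ solve the second system and have the same Cauchy data as $(E_1,H_1)$. By \eqref{maxwell},
\[
\Bc_1(E_1,E_2)-\Bc_2(\tilde E,E_2)=\frac i\om\int_\Om\curl(H_1-\tilde H)\cdot E_2-(H_1-\tilde H)\cdot\curl E_2,
\]
which vanishes in both cases. Also $\Bc_2(\tilde E-E_1,E_2)=0$, because $\tilde E-E_1\in H_0(\curl)$.
\end{proof}

\begin{lemma}\label{Lem::fred}
The restriction of $\mathcal L$ to $H_0(\curl)$ is a Fredholm operator.
\end{lemma}

\begin{proof}
Decompose $E\in H_0(\curl)$ orthogonally as $\na\Phi+E_0$, with $\Phi\in W^{1,2}_0(\Om)$ and $\dv E_0=0$. The map $E\mapsto E_0$ is compact into $L^2(\Om)$; see \cite{Pc84}. So $\Bc$ differs by a compact form from
\[
\int_\Om\gm\na\Phi\cdot\na\Phi'-\om^{-2}\int_\Om\left(\mu^{-1}\curl E_0\cdot\curl E_0'+E_0\cdot E_0'\right).
\]
Both blocks of this form are invertible by the Lax--Milgram lemma.
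\end{proof}

The next result uses singular solutions, in the spirit of Alessandrini \cite{Al90}. For the scalar equation the corresponding statement is due to Brown \cite{Br01}.

\begin{prop}\label{Prop::bdry}
Under the hypotheses of Theorem \ref{Thm::main} (i), the functions $\gm_1-\gm_2$ and $\mu_1-\mu_2$ belong to $W^{1,2}_0(\Om)$.
\end{prop}

\begin{proof}
For almost every $x_0\in\pa\Om$, the mean of $|\gm_j-\gm_j(x_0)|$ over $B(x_0,s)\cap\Om$ tends to $0$ with $s$, where $\gm_j(x_0)$ is the value of the trace \cite[Section 5.3]{EG92}. Fix such a point. For small $s$ choose $y_s\notin\Om$ with $|y_s-x_0|=s\approx\dist(y_s,\Om)$, and put
\[
N_s=c_s\curl\frac{e_3}{|x-y_s|},\qquad F_s=\curl N_s=c_s\na\pa_3\frac1{|x-y_s|},
\]
where $c_s>0$ is such that $\|F_s\|_{L^2(\Om)}=1$. On $\Om$ we have $|F_s|\approx c_s(s+|x-x_0|)^{-3}$. Hence $c_s\approx s^{3/2}$ and $\|N_s\|_{L^2(\Om)}\lesssim s$. Splitting $\Om$ at $|x-x_0|=\Lambda s$, and letting first $s\to0$ and then $\Lambda\to\infty$, we find
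\begin{equation}\label{conc}
\|(\gm_j-\gm_j(x_0))F_s\|_{L^2(\Om)}\to0.
\end{equation}
Since $\curl F_s=0$, for $E'\in H_0(\curl)$ we have
\[
\Bc_j(F_s,E')=\int_\Om(\gm_j-\gm_j(x_0))F_s\cdot E'+\gm_j(x_0)\int_\Om N_s\cdot\curl E'.
\]
Thus $\mathcal L_jF_s\to0$. By Lemma \ref{Lem::fred} the range of $\mathcal L_j$ contains a closed subspace of finite codimension, so it is closed. The open mapping theorem now gives solutions $E_{j,s}$ with $E_{j,s}-F_s\to0$ in $H(\curl)$. By \eqref{orth} and \eqref{conc},
\[
0=\lim_{s\to0}(\Bc_1-\Bc_2)(E_{1,s},E_{2,s})=\lim_{s\to0}\int_\Om(\gm_1-\gm_2)|F_s|^2=\gm_1(x_0)-\gm_2(x_0).
\]
The substitution $(E,H,\gm,\mu)\mapsto(H,-E,\mu,\gm)$ preserves \eqref{maxwell}, so the same argument applies to $\mu_1-\mu_2$.
\end{proof}

\section{A symmetric system for the potentials}

Throughout Sections 3--5, $(\gm,\mu)$ is an admissible pair on $\R^3$ such that
\begin{equation}\label{normal}
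\gm-1\text{ and }\mu-1\text{ belong to }W^{1,2}(\R^3)\text{ and have compact support in }B.
\end{equation}
Using the principal square root, put
\[
a=\gm^{1/2},\quad b=\mu^{1/2},\quad\alpha=\na a/a,\quad\beta=\na b/b,\quad\kappa=\om ab .
\]
Then $\alpha,\beta\in L^2$ and $\na\kappa=\kappa(\alpha+\beta)$. For $Z=(\varphi,A)\in\C\times\C^3$, with components numbered from $0$ to $3$, define $7\times4$ matrices by
\[
P_jZ=(\varphi e_j,\ e_j\times A,\ A_j),\qquad SZ=(-\alpha\varphi+i\kappa A,\ \beta\times A,\ -\beta\cdot A+i\kappa\varphi).
\]
Let $P=\sum_{j=1}^3P_j\pa_j$ and $\Dc=P+S$. A direct computation gives $P_j^tP_k+P_k^tP_j=2\delta_{jk}I$ and
\begin{equation}\label{sym}
P_jZ\cdot SZ'=-\alpha_j\varphi\varphi'+i\kappa(\varphi A_j'+\varphi'A_j)+\beta_jA\cdot A'-A_j'\,\beta\cdot A-A_j\,\beta\cdot A'.
\end{equation}
Hence $P_j^tS$ is symmetric, whatever the values of $\alpha$, $\beta$ and $\kappa$. Outside $B$ the matrix $S$ equals a constant $S_0$ with $S_0^tS_0=-\om^2I$. We set
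\begin{equation}\label{Qdef}
V=S-S_0,\qquad Q=S^tS+\om^2I-\sum_j\pa_j(P_j^tV).
\end{equation}
Then $Q$ is a symmetric matrix of distributions with compact support in $B$. By \eqref{sym} its first row is
\begin{equation}\label{Qrow}
Q_{00}=\dv\alpha+\alpha\cdot\alpha-\kappa^2+\om^2,\qquad Q_{0l}=-i\kappa(\alpha_l+\beta_l)-i\pa_l\kappa=-2i\pa_l\kappa\quad(l=1,2,3).
\end{equation}

We extend the coefficients periodically from the cube $[-\pi,\pi]^3$, over which all integrals and norms are taken unless otherwise stated. Fields and potentials will be \emph{antiperiodic}, meaning that $u(x+2\pi k)=(-1)^{k_1}u(x)$ for $k\in\Z^3$. Their frequencies lie in $\Gamma=\Z^3+\frac12e_1=-\Gamma$. For $\tau\ge1+2\om$ put
\[
\na_\pm=\na\pm\tau e_1,\qquad\Dc_\pm=\Dc\pm\tau P_1,\qquad L_\pm=-\na_\pm\cdot\na_\pm-\om^2 .
\]
The symbol of $L_\pm$ is $p(\pm\xi)$, where
\[
p(\xi)=|\xi|^2-\tau^2-\om^2-2i\tau\xi_1 .
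\]
Note that $|p|$ is even and that $|p|\ge\tau$ on $\Gamma$.

If $Z\in L^2$ then $SZ\in L^1$, so $\Dc Z$ is a distribution. Let $\Hc$ be the Hilbert space of antiperiodic $Z\in L^2$ with $\Dc Z\in L^2$. It contains the smooth antiperiodic functions. We define
\[
\|Z\|_\Hc^2=\|\Dc Z\|^2+\tau^2\|Z\|^2,\qquad\Fc(Z,Y)=\int\Dc_+Z\cdot\Dc_-Y .
\]
The product rule for the gradient, curl or divergence of $cu$ is valid if $c\in W^{1,2}\cap L^\infty$, $u\in L^2$, and the corresponding derivative of $u$ is in $L^1$; this follows by mollifying $c$. Hence $Z\in L^2$ belongs to $\Hc$ if and only if $\na(\varphi/a)$, $\curl(bA)$ and $\dv(A/b)$ are in $L^2$. In that case
\begin{equation}\label{Dform}
\Dc_\pm Z=\left(a\,\Ec_\pm Z,\ (i\om b)^{-1}\na_\pm\times\Ec_\pm Z,\ g_\pm Z\right),
\end{equation}
where
\[
\Ec_\pm Z=\na_\pm(\varphi/a)+i\om bA,\qquad g_\pm Z=b\,\na_\pm\cdot(A/b)+i\kappa\varphi .
\]
Thus $\varphi/a$ and $bA$ are the scalar and vector potentials of the field $\Ec_\pm Z$, and $g_\pm Z=0$ is a gauge condition. By \eqref{Dform},
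\begin{equation}\label{FB}
\Fc(Z,Y)=\Bc^\tau(\Ec_+Z,\Ec_-Y)+\int g_+Z\,g_-Y,
\end{equation}
where $\Bc^\tau(u,v)=\int\gm u\cdot v-\om^{-2}\mu^{-1}(\na_+\times u)\cdot(\na_-\times v)$.

\begin{lemma}\label{Lem::m}
For smooth $f$ and $Y\in\Hc$ let
\begin{equation}\label{mdef}
m(f,Y)=\int_BVf\cdot\Dc Y+(P+S_0)f\cdot VY .
\end{equation}
Then
\begin{equation}\label{Fm}
\Fc(f,Y)=\int L_+f\cdot Y+m(f,Y),\qquad\Fc(Y,f)=\int L_-f\cdot Y+m(f,Y).
\end{equation}
If $Y$ is also smooth, then $m(f,Y)=m(Y,f)=\langle Qf,Y\rangle$.
\end{lemma}

\begin{proof}
Write $\Dc^0_\pm=\Dc_\pm-V$. Then $\Dc^0_-Y\in L^1$ and
\[
\Fc(f,Y)=\int\Dc^0_+f\cdot\Dc^0_-Y+\int\left(\Dc^0_+f\cdot VY+Vf\cdot\Dc_-Y\right).
\]
Integrate by parts in the first integral. The relations for the $P_j$ and the symmetry of $P_j^tS_0$ show that it equals $\int L_+f\cdot Y$. In the second integral the terms containing $\tau$ cancel, since $P_1^tV$ is symmetric. This proves the first identity in \eqref{Fm}, and the second follows on changing the sign of $\tau$. For smooth $Y$, the symmetry of $P_j^tV$ turns the first order terms of \eqref{mdef} into $-\sum_j\langle\pa_j(P_j^tV)f,Y\rangle$. The other terms add up to $\int Sf\cdot SY-S_0f\cdot S_0Y$.
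\end{proof}

We next explain how to return to Maxwell's equations. Let $J$ be a smooth antiperiodic vector field that vanishes on $B$, and let $\mathbf j=(i\om^{-1}\na_+\cdot J,\,J)$. Since $a=b=1$ wherever $\mathbf j\ne0$, an integration by parts gives
\begin{equation}\label{current}
\int\mathbf j\cdot Y=\frac1{i\om}\int J\cdot\Ec_-Y,\qquad Y\in\Hc .
\end{equation}
Put $\Nc=\{Y\in\Hc:\Fc(\cdot,Y)=0\}$.

\begin{lemma}\label{Lem::gauge}
Suppose that $Z\in\Hc$ satisfies $\Fc(Z,Y)=\int\mathbf j\cdot Y$ for all $Y\in\Hc$.
\begin{enumerate}[(i)]
\item The function $g_+Z$ lies in a subspace of $L^2$ which is independent of $J$ and $Z$ and has dimension at most $\dim\Nc$.
\item If $g_+Z=0$, then $\Bc^\tau(\Ec_+Z,v)=\frac1{i\om}\int J\cdot v$ for all antiperiodic $v\in L^2$ with $\curl v\in L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The scalar operator $\mathcal G\Phi=\na_-\cdot(\mu^{-1}\na_-\Phi)+\om^2\gm\Phi$ is Fredholm of index zero between the antiperiodic spaces $W^{1,2}$ and $W^{-1,2}$. If $\mathcal G\Phi\in L^2$, then $Y_\Phi=(a\Phi,\ i(\om b)^{-1}\na_-\Phi)$ belongs to $\Hc$, and
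\[
\Ec_-Y_\Phi=0,\qquad g_-Y_\Phi=i\om^{-1}b\,\mathcal G\Phi .
\]
By \eqref{FB} and \eqref{current}, $b\,g_+Z$ annihilates the intersection of $L^2$ with the range of $\mathcal G$. This intersection has codimension at most $\dim\ker\mathcal G$ in $L^2$. Finally, \eqref{FB} shows that $\Phi\mapsto Y_\Phi$ maps $\ker\mathcal G$ injectively into $\Nc$.

(ii) By \eqref{FB} and \eqref{current} it suffices to write $v=\Ec_-Y$ with $Y\in\Hc$. For a large constant $\Lambda$, the Lax--Milgram lemma gives $\Phi\in W^{1,2}$ with $\dv(\mu^{-1}(\na_-\Phi-v))=\Lambda\Phi$. We take $Y=(a\Phi,\ (i\om b)^{-1}(v-\na_-\Phi))$.
\end{proof}

The form $\Fc$ becomes coercive once the low frequencies are damped. For $M\ge4$ let $R$ be the Fourier multiplier with symbol $\rho(\xi)=(1-|\xi|/(M\tau))_+$, and put
\[
\Theta=\diag(1/a,b,b,b),\qquad Z^*=\left(a\,\ov{\varphi/a},\ \ov A\right).
\]

\begin{lemma}\label{Lem::coer}
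The map $Z\mapsto Z^*$ is an antilinear involution of $\Hc$, and $\|Z^*\|_\Hc\approx\|Z\|_\Hc$. If $M$ is large enough, depending only on $\om$ and the bounds for the coefficients, then
\[
\RE\Big(\Fc(Z,Z^*)+M\tau^2\int\Theta^{-1}R\Theta Z\cdot Z^*\Big)\gtrsim\|Z\|_\Hc^2,\qquad Z\in\Hc .
\]
\end{lemma}

\begin{proof}
In this proof all constants are independent of $M$. Put $\Phi=\varphi/a$ and
\[
\Dc'Z=\left(a\na\Phi,\ b^{-1}\curl(bA),\ b\dv(A/b)\right).
\]
Then $\Dc Z$ and $\Dc_\pm Z$ differ from $\Dc'Z$ by $O(\tau|Z|)$. Since $b$ is real, $|Z^*|=|Z|$ and $|\Dc'Z^*|=|\Dc'Z|$, which gives the first assertion. Since $\RE\gm\ge c$, we also have
\[
\RE(Z\cdot Z^*)\gtrsim|Z|^2,\qquad\RE(\Dc'Z\cdot\Dc'Z^*)\gtrsim|\Dc'Z|^2 .
\]
Next,
\[
\int\Theta^{-1}(I-R)\Theta Z\cdot Z^*=\int\gm\,\ov\Phi\,(I-R)\Phi+\int(I-R)(bA)\cdot\ov{A/b}.
\]
We have $0\le1-\rho(\xi)\le|\xi|/(M\tau)$, and $|\xi||u\cdot\ov v|\le|\xi\times u||v|+|u||\xi\cdot v|$ for $u,v\in\C^3$. By Parseval's identity, both integrals on the right are $O((M\tau)^{-1}\|Z\|\|\Dc'Z\|)$. The expression in the lemma is therefore at least
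\[
c\|\Dc'Z\|^2-C\tau\|Z\|\|\Dc'Z\|+(cM-C)\tau^2\|Z\|^2,
\]
and the result follows for large $M$.
\end{proof}

From now on $M$ is fixed.

\section{Averages over rotations}

Fix $r>0$ and an integer $T\ge1+2\om+r$. Let $\tau$ be uniformly distributed in $[T,2T]$, and let $U$ be an independent rotation, distributed according to Haar measure on $SO(3)$. We write $\Ex$ for the expectation. We apply Section 3 to the rotated pair $(\gm(Ux),\mu(Ux))$, so that $\Hc$, $\Fc$, $m$ and $\Theta$ depend on $U$. If $Q$ is the potential of the original pair, then that of the rotated pair is $Q^U$, where for a matrix of distributions $F$ we set
\[
F^U(x)=\diag(1,U)^t\,F(Ux)\diag(1,U).
\]

We use three finite families of smooth antiperiodic functions. Let $\mathbf e_0,\dots,\mathbf e_3$ be the standard basis of $\C^4$, let $\psi_{\xi,l}=(2\pi)^{-3/2}e^{ix\cdot\xi}\mathbf e_l$, and let $\Gamma_0=\{\xi\in\Gamma:|\xi|\le2MT\}$. The first family is
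\[
G=\left(|p(\xi)|^{-1/2}\psi_{\xi,l}\right)_{\xi\in\Gamma_0,\ 0\le l\le3}.
\]
The other two consist of incident waves. Put $\lambda=(\tau^2+\om^2)^{1/2}$ and $\mathbf u(\theta)=(0,\cos\theta,\sin\theta)$, and let $\vartheta=\arcsin(r/2\lambda)$. For $1\le n\le T$ set $\theta_n=n/T$ and $\xi_n^\pm=\pm\lambda\mathbf u(\theta_n\pm\vartheta)$. For each sign these points are $\frac12$-separated, and
\begin{equation}\label{freq}
p(\xi_n^\pm)=p(-\xi_n^\pm)=0,\qquad\xi_n^++\xi_n^-=r\,\mathbf u'(\theta_n).
\end{equation}
Fix $\chi\in C_c^\infty((-\pi,\pi)^3)$ with $\chi\ge0$ and $\chi=1$ on $B$. On the cube we define
\begin{equation}\label{hdef}
h_n^\pm=\left(i\om^{-1}\na_\pm\cdot A_n^\pm,\ A_n^\pm\right),\qquad A_n^\pm=\chi\,e^{ix\cdot\xi_n^\pm}v_n^\pm .
\end{equation}
Here $v_n^+=-i\om\tau^{-1}e_1$. For the family $h^-$ we allow two polarizations: either $v_n^-=i\om\tau^{-1}e_1$ for all $n$, or $v_n^-=\mathbf u'(\theta_n-\vartheta)$ for all $n$. On $B$ we have $L_\pm h_n^\pm=0$ and $h_n^\pm=z_n^\pm e^{ix\cdot\xi_n^\pm}$ with $|z_n^\pm|\le2$. As $T\to\infty$,
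\begin{equation}\label{pol}
z_n^+=(1,0)+O(T^{-1}),\qquad z_n^-=\begin{cases}(1,0)+O(T^{-1})&\text{for the first polarization,}\\(0,\mathbf u'(\theta_n))+O(T^{-1})&\text{for the second.}\end{cases}
\end{equation}

For a family $X=(X_i)$ we write $Xc=\sum c_iX_i$. If $t$ is a bilinear form, $t[X,\tilde X]$ is the matrix defined by $\tilde c\cdot t[X,\tilde X]c=t(Xc,\tilde X\tilde c)$. A matrix of distributions $F$ is identified with the form $\langle Ff,\tilde f\rangle$. Finally, $m[X]$ is the operator $c\mapsto m(Xc,\cdot)\in\Hc'$.

If $\xi'\in\Gamma_0$ and $|\xi-\xi'|\le1$, then $|p(\xi)|\le|p(\xi')|+CT\lesssim|p(\xi')|$. Hence sums over $\Gamma_0$ with the weight $1/|p|$ are dominated by the corresponding integrals. In the coordinates $\xi_1$ and $\xi_2^2+\xi_3^2$ one sees that the image of Lebesgue measure under $p:\R^3\to\C$ has density at most $\pi/(2\tau)$. Therefore $\sum_{\Gamma_0}|p|^{-1}\lesssim T$, and
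\begin{equation}\label{size}
\sum_i\sup_B|X_i|^2\lesssim T,\qquad X\in\{G,h^+,h^-\}.
\end{equation}

\begin{lemma}\label{Lem::avg}
Let $X,\tilde X\in\{G,h^+,h^-\}$, and let $F$ be a $4\times4$ matrix function with compact support in $B$. Then:
\begin{enumerate}[(i)]
\item $\|F^U[X,\tilde X]\|\lesssim\|F\|_{L^\infty}$ and $\|F^U[X,G]\|\lesssim T^{-1/2}\|F\|_{L^\infty}$;
\item $\|F^U[X,\tilde X]\|_\tr\lesssim T\|F\|_{L^1}$;
\item $\Ex\|(\pa_jF)^U[X,\tilde X]\|_\HS^2\lesssim T\|F\|^2_{L^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|Gc\|\le T^{-1/2}|c|$. Since $\widehat\chi$ decays rapidly and the points $\xi_n^\pm$ are separated, Schur's test gives $\|h^\pm c\|_{L^2(B)}\lesssim|c|$. This proves (i). The matrix in (ii) is an integral over $x\in B$ of matrices with trace norm $\lesssim|F^U(x)|(\sum|X_i(x)|^2)^{1/2}(\sum|\tilde X_i(x)|^2)^{1/2}$. So (ii) follows from \eqref{size}.

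For (iii), put $F^\sharp(\eta)=\sup_{|\eta'-\eta|\le2}|\widehat F(\eta')|$ and $\Psi(\eta)=(1+|\eta|)^2F^\sharp(\eta)^2$. Since $F=\chi F$, the function $F^\sharp$ is bounded by the convolution of $|\widehat F|$ with a fixed rapidly decreasing function. Hence $\|F^\sharp\|_{L^2}+\|F^\sharp\|_{L^\infty}\lesssim\|F\|$, and
\begin{equation}\label{Psi}
\int_{\R^3}\frac{\Psi(\eta)}{(1+|\eta|)^2}\,d\eta+\int_{|\eta|\le CT}\frac{\Psi(\eta)}{T|\eta|}\,d\eta\lesssim\|F\|^2 .
\end{equation}
Apart from the weights $|p|^{-1/2}$ in $G$, the matrix entry belonging to the frequencies $\xi,\xi'$ is $O(|\xi+\xi'||\widehat F(U(\xi+\xi'))|)$. By transposition there are two cases to consider.

\emph{Case 1: $X=h^\pm$.} Fix $\xi^0=\xi_n^\pm$. Replacing each $\xi'$ by the unit ball around it, we bound the sum of the squared entries in the $n$th column by a constant times
\begin{equation}\label{column}
\int_{|\eta|\le CT}\frac{\Psi(\eta)\,d\eta}{|p(U^{-1}\eta-\xi^0)|}\qquad\text{or}\qquad\int_{|p(U^{-1}\eta-\xi^0)|\le CT}\Psi(\eta)\,d\eta,
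\end{equation}
according to whether $\tilde X$ is $G$ or a family of incident waves. For fixed $\eta$, the random variable $p(U^{-1}\eta-\xi^0)$ has the law of $|\eta|^2+2|\eta|\mathsf z$. Here $\mathsf z=\lambda\sigma_2+i\tau\sigma_1$, and $\sigma$ is uniform on $S^2$ and independent of $\tau$. The vector $k=\tau\sigma$ has density $\lesssim T^{-3}$ on the shell $T\le|k|\le2T$, and
\[
\mathsf z=k_2(1+\om^2/|k|^2)^{1/2}+ik_1 .
\]
On the shell $\pa\RE\mathsf z/\pa k_2\ge\frac12$. So $\mathsf z$ has density $\lesssim T^{-2}$ on $\C$, and $|\mathsf z|\lesssim T$. Consequently
\[
\Ex\,|p(U^{-1}\eta-\xi^0)|^{-1}\lesssim(T|\eta|)^{-1},\qquad\mathbb P\left(|p(U^{-1}\eta-\xi^0)|\le CT\right)\lesssim(1+|\eta|)^{-2}.
\]
By \eqref{Psi}, both expressions in \eqref{column} have expectation $\lesssim\|F\|^2$. We sum over the $T$ columns.

\emph{Case 2: $X=\tilde X=G$.} Replace both sums by integrals and rotate the variables by $U$. The vector $k=\tau Ue_1$ has density $\lesssim T^{-3}$, and $p(U^{-1}\xi)=q(\xi-ik)$ with $q(\zeta)=\zeta\cdot\zeta-\om^2$. Since $|p|$ is even, the expectation is bounded by a constant times
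\[
T^{-3}\int_{|\eta|\le CT}\Psi(\eta)I(\eta)\,d\eta,\qquad I(\eta)=\int_{\zeta\in\C^3,\ |\zeta|\le CT}\frac{d\zeta}{|q(\zeta)||q(\zeta+\eta)|},
\]
where $d\zeta$ is Lebesgue measure. To estimate $I(\eta)$ we may assume that $\eta=|\eta|e_3$. Then $q(\zeta+\eta)-q(\zeta)=|\eta|(2\zeta_3+|\eta|)$, so
\[
\frac1{|q(\zeta)||q(\zeta+\eta)|}\le\frac1{|\eta|\,\big|2\zeta_3+|\eta|\big|}\left(\frac1{|q(\zeta)|}+\frac1{|q(\zeta+\eta)|}\right).
\]
In the variables $w_\pm=\zeta_1\pm i\zeta_2$, both $q(\zeta)$ and $q(\zeta+\eta)$ have the form $w_+w_-+c(\zeta_3)$. The integral of $|w-w_0|^{-1}$ over a disc of radius $CT$ is $O(T)$, uniformly in $w_0\in\C$. Integrating successively in $w_-$, $w_+$ and $\zeta_3$, we get $I(\eta)\lesssim T^3/|\eta|$. Now \eqref{Psi} completes the proof.
\end{proof}

By \eqref{Qdef}, for every $\delta>0$ we can write
\begin{equation}\label{split}
Q=Q^\flat+F_0+\sum_{j=1}^3\pa_jF_j,\qquad Q^\flat\in C_c^\infty(B),\qquad\|F_0\|_{L^1}+\sum_{j=1}^3\|F_j\|_{L^2}\le\delta,
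\end{equation}
with all terms compactly supported in $B$. We can now count the directions in which the coefficients cannot be absorbed.

\begin{prop}\label{Prop::count}
For every $\ve>0$ there is a random variable $d=d(T,\tau,U)$, with $\Ex d=o(T)$ as $T\to\infty$, such that each of the operators
\begin{equation}\label{list}
Q^U[G,G],\qquad Q^U[h^\pm,G],\qquad m[G],\qquad m[h^\pm],\qquad[R,\Theta]:L^2\to L^2
\end{equation}
has at most $d$ singular values larger than $\ve$.
\end{prop}

\begin{proof}
We use \eqref{count}, the bound $\ve\,\#_\ve(\mathsf M)\le\|\mathsf M\|_\tr$, and the inequality $\#_{\ve+\ve'}(\mathsf M+\mathsf M')\le\#_\ve(\mathsf M)+\#_{\ve'}(\mathsf M')$.

Insert \eqref{split} into $Q^U[X,G]$. By Lemma \ref{Lem::avg} (i), the term coming from $Q^\flat$ has norm less than $\ve/5$ for large $T$. Parts (ii) and (iii) then give
\[
\limsup_{T\to\infty}T^{-1}\Ex\,\#_\ve(Q^U[X,G])\lesssim\delta/\ve+\delta^2/\ve^2 .
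\]
Since $\delta$ is arbitrary, the limit is $0$.

For a periodic function $c=\sum_{\eta\in\Z^3}c_\eta e^{ix\cdot\eta}$, the commutator $[R,c]$ has the matrix entries $(\rho(\xi+\eta)-\rho(\xi))c_\eta$. For fixed $\eta$ the difference is at most $|\eta|/T$ in modulus, and it is non-zero for $O(T^3)$ values of $\xi$. Thus
\[
\|[R,c]\|\le T^{-1}\sum|\eta||c_\eta|,\qquad\|[R,c]\|_\HS^2\lesssim T\|\na c\|^2 .
\]
Before rotating, write each of $1/a-1$ and $b-1$ as a function in $C_c^\infty(B)$ plus a function with $W^{1,2}$ norm at most $\delta$. Applying the first bound to the former and the second to the latter, we obtain $\#_\ve([R,\Theta])=o(T)$ uniformly in $\tau$ and $U$.

Finally, suppose that $f=ze^{ix\cdot\xi}$ on $B$, with $|z|=1$ and $|\xi|\le2MT$. Before rotating, approximate $\alpha$, $\beta$ and $\kappa-\om$ in $L^2$ by functions in $C_c^\infty(B)$. This gives a smooth matrix $V^\flat$ such that $\|V-V^\flat\|\le\delta$ and all $P_j^tV^\flat$ are symmetric. Replacing the two explicit factors $V$ in \eqref{mdef} by $V^\flat$ changes $m(f,Y)$ by $O(\delta\|Y\|_\Hc)$. After this replacement, an integration by parts turns \eqref{mdef} into
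\[
\int_BV^\flat f\cdot SY+S_0f\cdot V^\flat Y-\sum_j(P_j^t\pa_jV^\flat)f\cdot Y .
\]
Since $S\in L^2$, this is at most $C_\delta\|Y\|\le C_\delta T^{-1}\|Y\|_\Hc$ in modulus, where $C_\delta$ depends only on $\delta$, $\om$ and the pair. Hence $\|m(f,\cdot)\|_{\Hc'}=o(1)$ uniformly in $z,\xi,\tau,U$. By \eqref{size}, $\|m[X]\|_\HS^2=o(T)$ uniformly, and \eqref{count} applies.

We take for $d$ the sum of the three numbers $\#_\ve(Q^U[X,G])$, which are measurable in $(\tau,U)$, and of the uniform bounds just obtained.
\end{proof}

\section{Solutions on a subspace of small codimension}

We say that an operator is $O_d(\ve)$ if it is the sum of an operator of norm $\lesssim\ve$ and an operator of rank $\lesssim d$. No bound on the norm of the second term is required. Transposition, and multiplication by an operator of norm $\lesssim1$, preserve this property. The product of two such operators is $O_d(\ve^2)$.

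\begin{prop}\label{Prop::sol}
Let $\ve>0$ be small enough, depending only on $\om$ and the bounds for the coefficients. Fix $T$, $\tau$ and $U$, and suppose that each operator in \eqref{list} has at most $d$ singular values larger than $\ve$. Then there are a subspace $\mathcal V\subset\C^T$ of codimension $\lesssim d$ and a matrix $\mathsf E=O_d(\ve^2)$ with the following property. For every $c\in\mathcal V$ there is $Z\in\Hc$ such that $g_+Z=0$ and
\begin{align}
\Fc(Z,Y)&=\int L_+(h^+c)\cdot Y,&&Y\in\Hc,\label{sol1}\\
m(h^-c',Z)&=c'\cdot\left(Q^U[h^+,h^-]+\mathsf E\right)c,&&c'\in\C^T.\label{sol2}
\end{align}
The same holds with $+$ and $-$ interchanged and with $\Fc(Y,Z)$ in place of $\Fc(Z,Y)$.
\end{prop}

\begin{proof}
\emph{Step 1: a coercive problem.} We have $\Theta^{-1}R\Theta-R=\Theta^{-1}[R,\Theta]=R_0+R_1$, where $\|R_0\|\lesssim\ve$ and $\rank R_1\le d$. Put
\[
\Ac(Z,Y)=\Fc(Z,Y)+M\tau^2\int(R+R_1)Z\cdot Y .
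\]
For small $\ve$, Lemma \ref{Lem::coer} gives $\RE\Ac(Z,Z^*)\gtrsim\|Z\|_\Hc^2$. By the Lax--Milgram lemma, $\Ac$ defines an isomorphism $\Hc\to\Hc'$ with $\|\Ac^{-1}\|\lesssim1$. For smooth $f,\tilde f$ define $w(f)\in\Hc$ and $t(f,\tilde f)$ by
\begin{equation}\label{wdef}
\Ac(w(f),\cdot)=-m(f,\cdot),\qquad t(f,\tilde f)=m(\tilde f,f+w(f)).
\end{equation}
For $X,\tilde X\in\{G,h^+,h^-\}$, Lemma \ref{Lem::m} gives
\begin{equation}\label{tQ}
t[X,\tilde X]-Q^U[X,\tilde X]=-m[\tilde X]^t\Ac^{-1}m[X]=O_d(\ve^2).
\end{equation}
In particular $t[G,G]$, $t[h^+,G]$ and $t[G,h^-]$ are $O_d(\ve)$.

\emph{Step 2: reduction to a finite system.} Suppose that $w=w(f)$ satisfies $R_1w=0$. By \eqref{Fm} and \eqref{wdef},
\[
\Fc(f+w,Y)=\int(L_+f-M\tau^2Rw)\cdot Y,\qquad Y\in\Hc .
\]
Let $s=M\tau^2\rho$; it vanishes on $\Gamma\setminus\Gamma_0$. Testing the equation for $w$ against $\psi_{-\xi,l}$ and using \eqref{Fm}, we get
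\[
(p(\xi)+s(\xi))\int w\cdot\psi_{-\xi,l}=-t(f,\psi_{-\xi,l}).
\]
Moreover $\RE(p+s)\ge|\xi|^2-\tau|\xi|+(M-2)\tau^2\ge\tau^2$. So the matrix $\mathsf J$ given by
\[
(\mathsf Jy)_{\xi,l}=\frac{s(\xi)}{p(\xi)+s(\xi)}\,\frac{|p(\xi)|}{p(\xi)}\,y_{-\xi,l},\qquad\xi\in\Gamma_0,
\]
has norm $\lesssim1$. Combining these formulas, we find that if $f=h^+c+Gy$ and $R_1w(f)=0$, then
\begin{equation}\label{reduced}
\Fc(f+w(f),Y)=\int L_+(h^+c+G\tilde y)\cdot Y,\qquad\tilde y=(I+\mathsf Jt[G,G])y+\mathsf Jt[h^+,G]c .
\end{equation}
For small $\ve$ we can write $\mathsf Jt[G,G]=\mathsf K_0+\mathsf K_1$, with $\|\mathsf K_0\|\le\frac12$ and $\rank\mathsf K_1\lesssim d$.

\emph{Step 3: $\dim\Nc\lesssim d$.} Take $c=0$ in \eqref{reduced}. The matrix $I+\mathsf K_0+\mathsf K_1$ has a kernel of dimension $\lesssim d$. So as $y$ ranges over the subspace where $R_1w(Gy)=0$, the vector $\tilde y$ ranges over a subspace of codimension $\lesssim d$. The map $\tilde y\mapsto L_+G\tilde y$ is a bijection onto the space $\mathcal P$ of $\C^4$-valued trigonometric polynomials with frequencies in $\Gamma_0$. Hence all $Y\in\Nc$ annihilate a fixed subspace of $\mathcal P$ of codimension $\lesssim d$.

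It follows that $\Nc$ has a subspace of codimension $\lesssim d$ whose elements annihilate both $\mathcal P$ and the range of $R_1$. Since $R$ maps into $\mathcal P$, such an element $Y$ satisfies $\Ac(Y^*,Y)=\Fc(Y^*,Y)=0$, and so $Y=0$.

\emph{Step 4: the solutions.} Let $\Pi=-(I+\mathsf K_0)^{-1}\mathsf Jt[h^+,G]$, which is $O_d(\ve)$. For $c\in\C^T$ put
\[
f=h^+c+G\Pi c,\qquad Z=f+w(f).
\]
The conditions $\mathsf K_1\Pi c=0$ and $R_1w(f)=0$ define a subspace of codimension $\lesssim d$. On it $\tilde y=0$, so \eqref{reduced} gives \eqref{sol1}. By \eqref{hdef}, the source $L_+(h^+c)$ has the form required in Lemma \ref{Lem::gauge}. By part (i) of that lemma and Step 3, the linear map $c\mapsto g_+Z$ has rank $\lesssim d$ on this subspace. Let $\mathcal V$ be its kernel. Finally,
\[
m(h^-c',Z)=t(f,h^-c')=c'\cdot\left(t[h^+,h^-]+t[G,h^-]\Pi\right)c,
\]
and \eqref{sol2} follows from \eqref{tQ}.

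Interchanging $\na_+$ and $\na_-$ transposes $\Fc$ and replaces $p$ by $\ov p$, while $G$, $R$ and $m$ are unchanged. The proofs above and in Section 3 are unaffected, which gives the last assertion.
\end{proof}

\begin{prop}\label{Prop::unique}
Let $\ov\Om\subset B$. Let $(\gm_1,\mu_1)$ and $(\gm_2,\mu_2)$ be admissible pairs on $\R^3$ that satisfy \eqref{normal} and coincide outside $\Om$. If \eqref{orth} holds for all solutions $E_1,E_2$ in $\Om$, then the two pairs are equal.
\end{prop}

\begin{proof}
The hypotheses are invariant under rotations. Fix $r>0$, a polarization for $h^-$ and a small $\ve>0$. Let $d$ be the sum of the random variables given by Proposition \ref{Prop::count} for the two pairs. We study the $T\times T$ matrix
\[
\mathsf M=(Q_1-Q_2)^U[h^+,h^-].
\]

\emph{Step 1: $\mathsf M=O_d(\ve^2)$.} Apply Proposition \ref{Prop::sol} to the first rotated pair, and its last assertion to the second. This gives $\mathcal V_1,\mathsf E_1$ and $\mathcal V_2,\mathsf E_2$. Let $c\in\mathcal V_1$ and $c'\in\mathcal V_2$, with corresponding potentials $Z_1$ and $Z_2$. Write $h=h^+c$ and $h'=h^-c'$. Let $u_1=\Ec_+Z_1$ and $u_2=\Ec_-Z_2$, each formed with its own pair. Lemma \ref{Lem::gauge} (ii) and \eqref{current}, together with their counterparts for the opposite sign, give
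\[
\Bc_1^\tau(u_1,u_2)=\int L_+h\cdot Z_2,\qquad\Bc_2^\tau(u_1,u_2)=\int L_-h'\cdot Z_1 .
\]
The sources vanish on $B$, so the same lemma shows that $E_1=e^{\tau x_1}u_1$ and $E_2=e^{-\tau x_1}u_2$ are solutions in the rotated domain. The pairs agree outside this domain, so $(\Bc_1^\tau-\Bc_2^\tau)(u_1,u_2)=(\Bc_1-\Bc_2)(E_1,E_2)=0$. Hence the two integrals above are equal.

Next test the equation for $Z_1$ against $h'$, and the equation for $Z_2$ against $h$. By \eqref{Fm},
\[
\int L_+h\cdot h'=\int L_-h'\cdot Z_1+m_1(h',Z_1),\qquad\int L_-h'\cdot h=\int L_+h\cdot Z_2+m_2(h,Z_2).
\]
The left sides agree, so $m_1(h',Z_1)=m_2(h,Z_2)$. By \eqref{sol2} and the symmetry of $Q_2$, this says that
\[
c'\cdot(\mathsf M+\mathsf E_1-\mathsf E_2^t)c=0,\qquad c\in\mathcal V_1,\ c'\in\mathcal V_2 .
\]
Thus $\mathsf M+\mathsf E_1-\mathsf E_2^t$ has rank $\lesssim d$, as required.

\emph{Step 2: $\Ex\|\mathsf M\|_\tr=o(T)$.} Decompose $Q_1-Q_2$ as in \eqref{split}, and write $\mathsf M=\mathsf M^\flat+\mathsf M'$, where $\mathsf M^\flat$ comes from the smooth term. For $T\times T$ matrices $\|\cdot\|_\tr\le T^{1/2}\|\cdot\|_\HS$. So Lemma \ref{Lem::avg} gives $\|\mathsf M^\flat\|\le C_\delta$ and $\Ex\|\mathsf M'\|_\tr\lesssim\delta T$. By Step 1, all but $O(d)$ of the singular values of $\mathsf M$ are $O(\ve^2)$. The sum of the $k$ largest singular values is a norm, and therefore
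\[
\|\mathsf M\|_\tr\lesssim\ve^2T+d\,\|\mathsf M^\flat\|+\|\mathsf M'\|_\tr .
\]
Since $\Ex d=o(T)$, we get $\limsup T^{-1}\Ex\|\mathsf M\|_\tr\lesssim\ve^2+\delta$. Both $\ve$ and $\delta$ can be taken arbitrarily small.

\emph{Step 3: the diagonal entries.} Put $\eta_n=rU\mathbf u'(\theta_n)$, which is uniformly distributed on the sphere of radius $r$. Let $q_0=(Q_1-Q_2)_{00}$ and $\kappa_0=\kappa_1-\kappa_2$. By \eqref{Qrow}, \eqref{freq} and \eqref{pol},
\[
\mathsf M_{nn}=\begin{cases}\widehat{q_0}(\eta_n)+O(T^{-1})&\text{for the first polarization,}\\-2r\,\widehat{\kappa_0}(\eta_n)+O(T^{-1})&\text{for the second,}\end{cases}
\]
uniformly in $n$, $\tau$ and $U$. Since $\sum_n|\mathsf M_{nn}|\le\|\mathsf M\|_\tr$, Step 2 shows that $|\widehat{q_0}|$ and $|\widehat{\kappa_0}|$ have mean zero on the sphere of radius $r$. As $r$ is arbitrary, $q_0=\kappa_0=0$.

Let $\ell=\log a_1-\log a_2$, a compactly supported function in $W^{1,2}(\R^3)$. By \eqref{Qrow} we now have $\Delta\ell+(\alpha_1+\alpha_2)\cdot\na\ell=0$. The product rule gives $\dv(a_1a_2\na\ell)=0$, and hence $\int a_1a_2|\na\ell|^2=0$. Since $\RE(a_1a_2)>0$, we conclude that $\ell=0$. Thus $\gm_1=\gm_2$, and then $\kappa_1=\kappa_2$ gives $\mu_1=\mu_2$.
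\end{proof}

\section{A Carleman inequality on slabs}

For local data we need unique continuation through a $W^{1,3}$ medium. This is a first order counterpart of the results in \cite{Wo90,Wo92}, and we prove it by the scheme of \cite{Wo90,Sh24}. For a vector field $u$ we write $Du=(\curl u,\dv u)$.

\begin{lemma}\label{Lem::slab}
Let $u\in L^2(\R^3,\C^3)$ have compact support, and suppose that $Du\in L^{6/5}$. Then for all $\tau>0$ and all intervals $I$,
\[
\|e^{\tau x_1}u\|_{L^2(I\times\R^2)}\le C(1+\tau|I|)^{1/3}\|e^{\tau x_1}Du\|_{L^{6/5}(\R^3)},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $v=e^{\tau x_1}u$, $F=e^{\tau x_1}Du$ and $\zeta=\xi-i\tau e_1$, so that $\widehat F=-i(\zeta\times\widehat v,\zeta\cdot\widehat v)$. With $\xi'=(\xi_2,\xi_3)$ we have
\[
(\zeta\cdot\zeta)\widehat v=\zeta(\zeta\cdot\widehat v)-\zeta\times(\zeta\times\widehat v),\qquad\zeta\cdot\zeta=\big(\xi_1-i(\tau-|\xi'|)\big)\big(\xi_1-i(\tau+|\xi'|)\big).
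\]
The last factor has modulus at least $|\zeta|$. The modulus of the other is the distance $\delta(\xi)$ from $\xi$ to the circle $\{\xi_1=0,\ |\xi'|=\tau\}$. Hence $|\widehat v|\lesssim|\widehat F|/\delta$.

Where $\delta>\tau$ we have $\delta\ge|\xi|/2$. By the Sobolev inequality, the corresponding part of $v$ has $L^2$ norm $\lesssim\|F\|_{L^{6/5}}$. For $s=2^{-j}\tau$, $j\ge0$, let $v_s$ be the part of $v$ with frequencies in $\{s/2<\delta\le s\}$. This set has measure $\lesssim\tau s^2$, so the H\"older and Hausdorff--Young inequalities give
\[
\|v_s\|_{L^2}\lesssim s^{-1}(\tau s^2)^{1/3}\|\widehat F\|_{L^6}\lesssim(\tau/s)^{1/3}\|F\|_{L^{6/5}}.
\]
Since $|\xi_1|\le s$ on this set, Bernstein's inequality in $x_1$ gives
\[
\|v_s\|_{L^2(I\times\R^2)}\lesssim\min\{1,(s|I|)^{1/2}\}\|v_s\|_{L^2}.
\]
Summing the two geometric series, over $s\le|I|^{-1}$ and over $s>|I|^{-1}$, proves the lemma.
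\end{proof}

The constant in Lemma \ref{Lem::slab} is unbounded in $\tau$. We make up for this with the following result of Wolff \cite{Wo90}; see also \cite[Lemma 4.5]{Sh24}.

\begin{lemma}\label{Lem::wolff}
Let $\sigma$ be a finite positive measure on $\R$ with compact support, and let $d\sigma_k(t)=e^{kt}d\sigma(t)$. For every $N>0$ there are disjoint intervals $I_j$ and numbers $k_j\in[N,2N]$ such that
\[
\sigma_{k_j}(I_j)\ge\tfrac12\sigma_{k_j}(\R),\qquad\sum_j|I_j|^{-1}\ge cN,
\]
where $c>0$ is an absolute constant.
\end{lemma}

\begin{prop}\label{Prop::ucp}
Let $O\subset\R^3$ be open and connected, and let $(\gm,\mu)$ be an admissible pair in $W^{1,3}_{\mathrm{loc}}(O)$. If $E,H\in L^2_{\mathrm{loc}}(O)$ satisfy \eqref{maxwell} in $O$ and vanish on a non-empty open set, then they vanish in $O$.
\end{prop}

\begin{proof}
Suppose not. Then there is a ball $B'\Subset O$ on which $u=(E,H)$ vanishes, and a point $x_0\in\pa B'\cap\supp u$. Let $\iota$ be the inversion in $\pa B'$. Its Jacobian matrix $\iota'$ is a smooth positive function $c_\iota$ times an orthogonal matrix of determinant $-1$. Near $x_0$, the fields $(\iota')^tE\circ\iota$ and $-(\iota')^tH\circ\iota$ satisfy \eqref{maxwell} with the coefficients $c_\iota\,\gm\circ\iota$ and $c_\iota\,\mu\circ\iota$. After this transformation and a rigid motion, we may assume that $x_0=0$, that $B'\subset\{x_1<0\}$, and that near $0$ the support of $u$ lies in $\ov{B'}$.

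Since $\dv(\gm E)=\dv(\mu H)=0$, we have $|Du|\le V_*|u|$ near $0$, where $V_*=C(1+|\na\gm|+|\na\mu|)\in L^3$. For small $s>0$ consider the cap $\mathcal K_s=\ov{B'}\cap\{x_1\ge-2s\}$. Multiply $u$, near $0$, by a smooth function of $x_1$ that equals $1$ for $x_1\ge-s$ and $0$ for $x_1\le-2s$. We obtain $f\in L^2(\R^3)$, supported in $\mathcal K_s$, with
\[
|Df|\le V_*|f|+g,\qquad g\in L^{6/5},\qquad\supp g\subset\{x_1\le-s\}.
\]
Since $0\in\supp f$, we have $\|e^{\tau x_1}g\|_{L^{6/5}}\le\|e^{\tau x_1}V_*f\|_{L^{6/5}}$ for all large $\tau$.

Let $\sigma$ be the image of the measure $(V_*|f|)^{6/5}dx$ under $x\mapsto x_1$, and apply Lemma \ref{Lem::wolff} with $N$ large. If some $I_j$ is shorter than $1/N$, we keep only that interval and enlarge it to length $1/N$. So we may assume that $N|I_j|\ge1$ for all $j$. Put $\tau_j=5k_j/6$ and $\mathcal K_{s,j}=\mathcal K_s\cap(I_j\times\R^2)$. By H\"older's inequality and Lemma \ref{Lem::slab},
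\begin{align*}
\|e^{\tau_jx_1}V_*f\|_{L^{6/5}}&\le2^{5/6}\|V_*\|_{L^3(\mathcal K_{s,j})}\|e^{\tau_jx_1}f\|_{L^2(I_j\times\R^2)}\\
&\lesssim\|V_*\|_{L^3(\mathcal K_{s,j})}(N|I_j|)^{1/3}\|e^{\tau_jx_1}V_*f\|_{L^{6/5}} .
\end{align*}
The left side is finite and non-zero, so $\int_{\mathcal K_{s,j}}V_*^3\gtrsim(N|I_j|)^{-1}$. The sets $\mathcal K_{s,j}$ are disjoint, and summing gives $\int_{\mathcal K_s}V_*^3\gtrsim1$ with an absolute constant. This is false for small $s$.
\end{proof}

It remains to assemble the pieces.

\begin{proof}[Proof of Theorem \ref{Thm::main}]
After a dilation, which only changes $\om$, we may assume that $\ov\Om\subset B$. In both cases $\gm_1-\gm_2$ and $\mu_1-\mu_2$ lie in $W^{1,2}_0(\Om)$. For (i) this is Proposition \ref{Prop::bdry}, and for (ii) the differences have compact support.

The values of $\gm_1$ lie in a compact convex subset of $\{\RE z>0\}$ that contains $1$. Extend $\gm_1$ to $\R^3$ so that $\gm_1-1\in W^{1,2}$ has compact support in $B$, and compose with the nearest point projection onto that convex set. Do the same for $\mu_1$, using a compact interval in $(0,\infty)$. Extend $(\gm_2,\mu_2)$ by $(\gm_1,\mu_1)$ outside $\Om$. Both extended pairs are admissible and satisfy \eqref{normal}. By Proposition \ref{Prop::unique} it suffices to prove \eqref{orth} for all solutions. In case (i) this is Lemma \ref{Lem::orth}.

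In case (ii), choose a ball $B_0$ centered at a point of $\Sigma$. We take it so small that $\ov{B_0}\cap K=\emptyset$, that $\ov{B_0}\cap\pa\Om\subset\Sigma$, and that reflection across the Lipschitz graph extends the common coefficients from $B_0\cap\Om$ to an admissible pair in $W^{1,3}(B_0)$. By Lemma \ref{Lem::orth}, \eqref{orth} holds for solutions in $\Yc$. The form $\Bc_1-\Bc_2$ is an integral over $K$. So it is enough to show, for each of the two pairs, that the solutions in $\Yc$ are dense among all solutions for the seminorm $\|E\|_{L^2(K)}+\|\curl E\|_{L^2(K)}$.

Let $\Lambda(v)=\int_Kf_1\cdot v+f_2\cdot\curl v$, with $f_1,f_2\in L^2(K)$, vanish on the solutions in $\Yc$. Then $\Lambda=\Lambda_0\circ\mathcal L$ on $\Yc$, for a linear functional $\Lambda_0$ on $\mathcal L\Yc$. By Lemma \ref{Lem::fred} and the open mapping theorem, $\Lambda_0$ is continuous on $\mathcal LH_0(\curl)$. This subspace is closed and of finite codimension, so $\Lambda_0$ is continuous. The Hahn--Banach theorem gives $u\in H_0(\curl)$ with
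\[
\Lambda(v)=\Bc(v,u),\qquad v\in\Yc .
\]
The extension of $u$ by zero is therefore a solution in the connected open set $(\Om\setminus K)\cup B_0$, and it vanishes on $B_0\setminus\ov\Om$. By Proposition \ref{Prop::ucp}, $u=0$ in $\Om\setminus K$. Let $E$ be any solution in $\Om$, and let $\chi_0\in C_c^\infty(\Om)$ equal $1$ near $K$. Then
\[
\Lambda(E)=\Lambda(\chi_0E)=\Bc(\chi_0E,u)=\Bc(E,u)=0 .
\]
This proves the density, and with it the theorem.
\end{proof}

\end{document}
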